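\documentclass[leqno,a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Thm}{\indent Theorem}[section]
\newtheorem{MThm}[Thm]{\indent Main Theorem}
\newtheorem{Prop}[Thm]{\indent Proposition}
\newtheorem{Lem}[Thm]{\indent Lemma}
\newtheorem{Cor}[Thm]{\indent Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{\indent Definition}
\newtheorem{Rem}[Thm]{\indent Remark}
\newtheorem{Cons}[Thm]{\indent Construction}

\newenvironment{Proof}{{\it Proof.}\quad}{\hfill{\bf q.e.d.}\par\medskip}
\newenvironment{Proofof}[1]{{\it Proof of #1.}\quad}{\hfill{\bf q.e.d.}\par\medskip}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\Fu}{\mathfrak{u}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Sp}{\operatorname{Sp}}
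\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{K\"ahler hyperbolicity and corners:\\ spectral gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We find all degrees in which zero belongs to the spectrum of the combinatorial
$\ell^2$-Laplacian of a mapping class group, or of a Siegel modular group.
In particular, all Novikov--Shubin invariants of mapping class groups equal $\infty^+$.
For every arithmetic group of Hermitian type, the Laplacian is shown to be invertible
below the middle degree.
\end{abstract}

\bigskip

\noindent {\footnotesize Math.\ Subj.\ Class.\ (2020) numbers:
20J06 (11F75, 32Q15, 57K20, 58J50).}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Let $\Gamma$ be a group with a finite classifying space, and $\Delta_k$ the
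\emph{combinatorial Laplacian} on the square summable $k$-cochains of the universal cover.
Write $\Sigma(\Gamma)$ for the set of degrees $k$ in which $\Delta_k$ is not invertible.
This set is an invariant of the commensurability class of $\Gamma$. We shall compute it
for mapping class groups and for Siegel modular groups. \\

The determination of $\Sigma(\Gamma)$ is the precise form of the
\emph{zero-in-the-spectrum question} \cite{L}. The $\ell^2$-Betti numbers do not suffice
to answer it, since they only measure the kernels of the $\Delta_k$. The spectrum near zero
is measured by the \emph{Novikov--Shubin invariants} $\alpha_k$ \cite[Chap.~2]{Lu};
by definition, $\alpha_k = \infty^+$ if the $k$-th differential of the $\ell^2$-chain
complex has closed range. Lott and L\"uck \cite{LL} conjectured that Novikov--Shubin
invariants are always positive. This fails in general \cite{Gra}, and so has to be
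decided for each class of groups. \\

For the fundamental group of a \emph{closed} aspherical manifold, one may replace cochains
by differential forms. In this way, $\Sigma(\Gamma)$ is known for uniform lattices in
semi-simple groups \cite{B,LM,O}. If the manifold is K\"ahler hyperbolic, of complex
dimension $N$, then $\Sigma(\Gamma) = \{ N \}$ by a theorem of Gromov \cite{G}. \\

The manifolds considered here have finite volume, but are not compact. Differential forms
still compute the $\ell^2$-Betti numbers \cite{CG1}. Thus, McMullen's theorem that moduli
space is K\"ahler hyperbolic \cite{Mc} shows that the $\ell^2$-Betti numbers of mapping
class groups vanish outside the middle degree. However, forms no longer compute the
spectrum near zero (cmp.~\cite{KKRS}). For instance, on the Siegel space of genus two,
zero lies in the spectrum only in degree $3$, while we shall see that
$\Sigma(\Sp_4(\BZ)) = \{ 3,4 \}$.

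For non-uniform lattices, bounds on Novikov--Shubin invariants were obtained for hyperbolic
three-manifolds in \cite{LL}, and in $\BQ$-rank one by Kammeyer \cite{K}.
In higher rank, the strongest earlier result we know of is due to Bader and Sauer
\cite{BaS1}. It concerns all unitary coefficients without invariant vectors, and implies that
$\Delta_k$ is invertible for $k$ less than the real rank of the ambient simple group;
for $\Sp_{2g}(\BZ)$, this means $k < g$. We refer to \cite{BaS2} for a survey, which
includes improvements in rank one due to L\'opez Neumann and Paucar.
For mapping class groups, we know of no earlier determination of $\Sigma$ beyond the cases
of small complexity, nor of a proof that the Novikov--Shubin invariants are positive. \\

Our Main Theorem~\ref{5MT} concerns the mapping class group $\Mod_{g,n}$ of a surface of
genus $g$ with $n$ punctures, where $2g-2+n>0$. It states that
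\[
\Sigma (\Mod_{g,n}) = \{ 3g-3+n \} \; .
\]
Thus, $\Mod_{g,n}$ behaves like the fundamental group of a closed K\"ahler hyperbolic
manifold, although its virtual cohomological dimension ($4g-5$ if $n=0$ \cite{Hr}) is in
general much larger than $3g-3+n$. All its Novikov--Shubin invariants equal $\infty^+$,
so the Lott--L\"uck conjecture holds for its classifying space. It also has a non-zero
\emph{higher Kazhdan projection} in the sense of \cite{LNP} (Corollary~\ref{5C}).

For an arithmetic group $\Gamma$ whose symmetric space is Hermitian, of complex dimension
$N$, we prove that
\[
\min \Sigma(\Gamma) = N
\]
(Corollary~\ref{4A}). Above the middle degree, the two classes of groups behave in opposite
ways. According to Main Theorem~\ref{6MT},
\[
\Sigma \bigl( \Sp_{2g}(\BZ) \bigr)
= \Bigl\{ k \in \BZ \;\Big|\; \frac{g(g+1)}{2} \le k \le g^2 \Bigr\} \; ,
\]
that is, every degree from the middle up to the virtual cohomological dimension occurs.
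Our method needs a complex structure, and does not determine $\Sigma(\SL_n(\BZ))$. \\

All three results are proved on a compact manifold with corners $\hat{M}$, whose interior
is the moduli space or locally symmetric variety $M$. On $\hat{M}$, cohomology classes are
represented by smooth forms. Seen from $M$, these have moderate growth. They become square
integrable for a suitable weight, and we show that Gromov's vanishing survives that weight
in degrees below $N$. The degrees above $N$ are then governed by the faces of $\hat{M}$. \\

The paper is organized as follows.

Section~\ref{1} expresses $\Sigma(\Gamma)$ through cohomology with coefficients in
tempered representations (Proposition~\ref{1B}), and studies products and central extensions.

Section~\ref{2} isolates the three geometric properties that we use
(Definition~\ref{2A}), and checks them in our two settings.

Section~\ref{3} contains the analysis. It combines Gromov's idea of twisting by a line bundle
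of small curvature \cite{G} with the use, due to Donnelly and Fefferman \cite{DF}, of a
potential whose gradient is bounded in the metric it defines. Our weight is modelled on the
one of Carlson and Griffiths \cite{CaG}.

Section~\ref{4} deduces vanishing below the middle degree (Main Theorem~\ref{4MT}).

In Section~\ref{5}, we apply this vanishing to the stabilizers of the faces of Harvey's
bordification. It follows that cohomology with compact supports vanishes below the middle
degree, too, and Main Theorem~\ref{5MT} results by duality.

In Section~\ref{6}, we extend classes from the faces of the Borel--Serre compactification
to the interior, in the manner of Harder's Eisenstein cohomology \cite{Hd}. With
$\ell^2$-coefficients, no analytic continuation is needed. \\

{\bf Conventions}: Groups are countable. A group is \emph{of type F} if it has a finite
classifying space. Representations are unitary, on separable Hilbert spaces, unless stated
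otherwise. We use the same symbol for a representation and the associated local system.
Cohomology is unreduced; reduced cohomology is denoted by $\bar{H}$.

\section{Cohomology with tempered coefficients}
\label{1}

A representation of a group $\Gamma$ is \emph{tempered} if it is weakly contained in
$\ell^2(\Gamma)$, that is, if it extends to the reduced $C^*$-algebra $C_r^*(\Gamma)$.
This property is preserved by restriction, by induction, and by twisting with a unitary
character. If $\Gamma'$ is an amenable sub-group, then $\ell^2(\Gamma' \backslash \Gamma)$
is tempered \cite[App.~F, G]{BHV}.

\begin{Def} \label{1A}
Denote by $\Sigma(\Gamma)$ the set of integers $k$ such that $H^k(\Gamma,\pi) \ne 0$ for
some tempered representation $\pi$ of $\Gamma$.
\end{Def}

The set $\Sigma(\Gamma)$ does not change on passing to a sub-group of finite index: one
inclusion holds since restriction is injective on cohomology, the other by Shapiro's Lemma.
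For groups of type F, Definition~\ref{1A} agrees with the one from the introduction,
by the following standard fact (cmp.~\cite{BaS2}).

\begin{Prop} \label{1B}
Let $(Y,Y')$ be a finite CW-pair, with a Galois covering of $Y$ with group $\Gamma$.
Let $\Delta_k = d^*d + dd^*$ be the Laplacian of the relative cochain complex, considered
as a square matrix over $\BZ[\Gamma]$. The following are equivalent. \\[0.1cm]
(a)~$\Delta_k$ is invertible in the regular representation. \\[0.1cm]
(b)~$H^k(Y,Y';\pi) = 0$ for all tempered $\pi$. \\[0.1cm]
(c)~$H^k(Y,Y';\pi) = 0$ for all irreducible tempered $\pi$. \\[0.1cm]
(d)~$H_k(Y,Y';\pi) = 0$ for all tempered $\pi$.
\end{Prop}

\begin{Proof}
The chain complex with coefficients in $\pi$ is adjoint to the cochain complex.
If (a) holds, then the inverse of $\Delta_k$ has entries in $C_r^*(\Gamma)$. Hence
$\Delta_k$ is invertible in every tempered $\pi$. It commutes with $d^*d$ and with $dd^*$.
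Therefore, each cocycle $x$ equals $dd^* \Delta_k^{-1} x$, and each cycle $x$ equals
$d^*d \Delta_k^{-1} x$. This proves (b), (c) and (d).

If (a) fails, then some pure state of the matrix algebra over $C_r^*(\Gamma)$ vanishes on
the positive element $\Delta_k$. The GNS construction yields an irreducible tempered $\pi$,
and a non-zero $\pi$-valued cochain killed by $\Delta_k$. This cochain is both a cocycle and
a cycle, and it is orthogonal to the coboundaries and to the boundaries. So (b), (c) and (d)
all fail.
\end{Proof}

\begin{Cor} \label{1C}
Let $\Gamma_1$ and $\Gamma_2$ be virtually of type F. If
$\Sigma(\Gamma_i) \subset [m_i,\infty)$ for $i=1,2$, then
$\Sigma(\Gamma_1 \times \Gamma_2) \subset [m_1+m_2,\infty)$.
\end{Cor}

\begin{Proof}
We may assume that both groups are of type F. The $k$-th Laplacian of the product is the
direct sum of the operators $\Delta_p \otimes 1 + 1 \otimes \Delta_q$, for $p+q = k$.
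If $k < m_1+m_2$, then in each of them, one of the two positive summands is invertible.
\end{Proof}

\begin{Prop} \label{1D}
Let $1 \to Z \to E \to Q \to 1$ be a central extension, with $Z \cong \BZ^r$, and $Q$
virtually of type F. Assume that there is a map $\tau: E \to Z \otimes \BR$ such that
\[
\tau(xy) - \tau(x) - \tau(y) \quad (x,y \in E) \qquad \text{and} \qquad
\tau(z) - z \quad (z \in Z)
\]
are bounded. If $\Sigma(Q) \subset [m,\infty)$, then $\Sigma(E) \subset [m,\infty)$.
\end{Prop}

\begin{Proof}
We may assume that $Q$, and hence $E$, is of type F. Choose a set-theoretical section
$s: Q \to E$ such that $\tau \circ s$ is bounded. The cocycle
$c(q,q') := s(q)s(q')s(qq')^{-1}$ then takes only finitely many values.
For a unitary character $\chi$ of $Z$, the induced representation $\lambda_\chi$ of $E$ acts
on $\ell^2(Q)$ by
\[
\lambda_\chi \bigl( z s(q) \bigr) \delta_{q'} = \chi \bigl( z \, c(q,q') \bigr) \delta_{qq'} \; .
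\]
Therefore, the map $\chi \mapsto \lambda_\chi(f)$ is norm continuous, for each
$f \in \BC[E]$. The regular representation of $E$ is the direct integral of the
$\lambda_\chi$, and $\lambda_1$ is the regular representation of $Q$.

Let $k \in \Sigma(E)$. By Proposition~\ref{1B}, there is an irreducible tempered $\pi$ with
$H^k(E,\pi) \ne 0$. The group $Z$ acts on $\pi$ by a character. That character is trivial,
as central elements act trivially on cohomology. Let
$\psi \in C(\hat{Z}) = C^*_r(Z) \subset C_r^*(E)$ satisfy $0 \le \psi \le 1$ and
$\psi(1) = 1$. Then
\[
\| \pi(f) \| = \| \pi(\psi f) \| \le \sup_{\chi \in \supp \psi} \| \lambda_\chi(f) \| \; .
\]
Shrinking the support of $\psi$, we get $\| \pi(f) \| \le \| \lambda_1(f) \|$. Thus, $\pi$ is
a tempered representation of $Q$. The $Q$-modules $H^q(Z,\pi)$ are finite sums of copies of
$\pi$, and so $H^p(Q,H^q(Z,\pi)) = 0$ for $p < m$. The Hochschild--Serre spectral sequence
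shows that $k \ge m$.
\end{Proof}

\section{The geometric set-up}
\label{2}

\begin{Def} \label{2A}
A connected complex manifold $M$ is called \emph{admissible} if there are a compact
manifold with corners $\hat{M}$ with interior $M$, a K\"ahler form $\omega$ on $M$ of finite
volume, a proper smooth function $L: M \to [1,\infty)$, and positive constants $a$, $B$, $C$
such that the following hold.
\begin{enumerate}
\item[(A1)] On the universal cover of $M$, we have $\omega = d\theta$, for a smooth real
form $\theta$ with $|\theta|_\omega \le B$.
\item[(A2)] $i \partial \db L \le C \omega$.
\item[(A3)] Every smooth $1$-form $\alpha$ on $\hat{M}$ satisfies $|\alpha|_\omega = O(L^a)$
on $M$.
\end{enumerate}
\end{Def}

In both of our examples, $\hat{M}$ comes from the real oriented blow-up of a divisor $D$ with
normal crossings. Consider a small chart with coordinates
$(t_1,\ldots,t_m,z_1,\ldots,z_{N-m})$, in which $D$ is given by $t_1 \cdots t_m = 0$. Write
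$t_j = r_j e^{i\vartheta_j}$, and
\[
y := 1 + \sum_j |\log r_j| \; .
\]
The $r_j$, $\vartheta_j$ and $z_l$ are coordinates on the blow-up. We have
$dr_j = r_j \operatorname{Re}(dt_j/t_j)$ and $d\vartheta_j = \operatorname{Im}(dt_j/t_j)$.
Hence (A3) holds as soon as $y = O(L)$, and the local sections of $\Omega^1(\log D)$ have
norm $O(y^a)$. \\

Let $2g-2+n > 0$. Denote by $\CT$ the Teichm\"uller space of a surface $S$ of genus $g$ with
$n$ punctures, and by $\Mod_{g,n}$ the pure mapping class group of $S$. The dimension of
$\CT$ equals $N = 3g-3+n$. Let $D$ be the boundary of the Deligne--Mumford orbifold
$\overline{\CM}_{g,n}$. The universal cover $\hat{\CT}$ of the real oriented blow-up of
$\overline{\CM}_{g,n}$ along $D$ is a contractible manifold with corners, with interior
$\CT$. The group $\Mod_{g,n}$ acts on it properly and cocompactly. This is Harvey's
bordification (\cite{Hv}, \cite[Sect.~1]{Lo}, \cite[Chap.~X, XV]{ACG}).

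\begin{Prop} \label{2B}
Let $\Gamma \subset \Mod_{g,n}$ be torsion free, and of finite index. Then
$M := \Gamma \backslash \CT$ is admissible, with $\hat{M} := \Gamma \backslash \hat{\CT}$.
\end{Prop}

\begin{Proof}
According to \cite[Thm.~1.1]{Mc}, there is a K\"ahler form $\omega$ on moduli space, of finite
volume and satisfying (A1), whose metric is comparable to the Teichm\"uller metric.
We need the following two estimates for its dual norm (cmp.~\cite{Ma}):
\begin{enumerate}
\item[$(*)$] near a point of $\overline{\CM}_{g,n}$, holomorphic sections of
$\Omega^1(\log D)$ have norm $O(y)$, and holomorphic sections of $\Omega^1$ have bounded norm.
\end{enumerate}
Indeed, the dual of the Teichm\"uller norm is the $L^1$-norm of quadratic differentials.
A section of $\Omega^1(\log D)$ is a holomorphic family of quadratic differentials on the
universal stable curve, with at most simple poles at the marked points, and the following
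shape at the nodes (see \emph{e.g.} \cite{HK}). Near the $j$-th node, the universal curve is
given by $uv = t_j$, and the differential equals
\[
f(u,v,w) \, (du/u)^2 \; ,
\]
where $f$ is holomorphic, and $w$ stands for the coordinates of the base other than $t_j$.
The section lies in $\Omega^1$ if and only if $f(0,0,w)$ vanishes identically, at each node.
Now $f(u,v,w) = f(0,0,w) + O(|u|+|v|)$. Thus, the contribution of the annulus $uv = t_j$ to
the $L^1$-norm is
\[
O \bigl( 1 + |f(0,0,w)| \cdot |\log r_j| \bigr) \; .
\]
The contribution of the rest of the curve is bounded. This proves $(*)$.

Let $s$ be the canonical section of $\mathcal{O}(D)$, and choose a smooth metric on this line
bundle. Define $L$ as the pull-back to $M$ of $C_0 - \log \|s\|^2$, for a large constant
$C_0$. Locally, $L = 2y + O(1)$. So $L$ is proper, and (A3) follows from $(*)$. The form
$i \partial \db L$ extends smoothly to $\overline{\CM}_{g,n}$. By the second part of $(*)$,
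it is bounded with respect to $\omega$. This gives (A2).
\end{Proof}

An arithmetic sub-group of a semi-simple group over $\BQ$ will be called
\emph{of Hermitian type} if the associated symmetric space $X$ is Hermitian.

\begin{Prop} \label{2C}
Let $\Gamma$ be a neat arithmetic group of Hermitian type, acting holomorphically on $X$.
Then $M := \Gamma \backslash X$ is admissible.
\end{Prop}

\begin{Proof}
Let $\omega$ be an invariant K\"ahler form. It has finite volume on $M$, and satisfies (A1)
\cite[Sect.~0]{G}. If $M$ is compact, take $L = 1$. Else, choose a smooth toroidal
compactification, whose boundary $D$ has normal crossings \cite{AMRT}, and let $\hat{M}$ be
its real oriented blow-up. We use two results of Mumford \cite[Thm.~3.1, Prop.~3.4]{Mu}.
First, in a local frame of $\Omega^1(\log D)$, the entries of the invariant metric are bounded
by a power of $y$. Second, $\det \Omega^1(\log D)$ is the pull-back of an ample line bundle
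$\mathcal{L}$ on the Baily--Borel compactification.

Choose $k > 0$, and sections $f_1,\ldots,f_e$ of $\mathcal{L}^k$ whose common zero set is the
boundary of the Baily--Borel compactification. Put $F := \sum_l \|f_l\|^2$, using the
invariant norm. This function is smooth and positive on $M$. Near $D$, we have
$F = O(r_1^2 \cdots r_m^2 \, y^{a'})$, for some $a'$. Thus, for a large constant $C_0$, the
function $L := C_0 - \log F$ is proper, is at least $1$, and satisfies $y = O(L)$.
This gives (A3).

In a local holomorphic trivialization, $\log \sum_l |f_l|^2$ is plurisubharmonic. Hence
$i \partial \db L$ is at most the curvature form of the invariant metric on $\mathcal{L}^k$.
The latter form is invariant, and therefore bounded by a multiple of $\omega$. This gives (A2).
\end{Proof}

\section{The analytic set-up}
\label{3}

Fix an admissible manifold $M$ of dimension $N$, together with data as in
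Definition~\ref{2A}. Denote by $X$ its universal cover, and by $\Gamma$ its fundamental group.
Also fix a tempered representation $\pi$ of $\Gamma$.

\begin{Cons} \label{3A}
Put
\[
\kappa := \frac{1}{8B^2} \; , \qquad b := 1 + 2aN \; ,
\]
and then choose $c > 0$ so large that $bC/(1+c) \le \kappa/2$. Define
\[
\varphi := b \log (L+c) \; , \qquad \omega_1 := \kappa \omega - i \partial \db \varphi \; .
\]
\end{Cons}

The constant $c$ is chosen last. This is what allows the weight $e^{-\varphi}$ to decay like
a high power of $L$, while the positive part of its curvature remains small.

\begin{Lem} \label{3B}
(a)~We have
\[
\omega_1 \ge \frac{\kappa}{2} \, \omega + \frac{1}{b} \, i \partial \varphi \wedge \db \varphi \; .
\]
(b)~The form $\omega_1$ defines a complete K\"ahler metric, for which both $d\varphi$ and
$i \partial \db \varphi$ are bounded. \\[0.1cm]
(c)~The volume of $M$ with respect to $\omega_1$ is finite.
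\end{Lem}

\begin{Proof}
(a): use (A2), and the formula
\[
i \partial \db \varphi = \frac{b}{L+c} \, i \partial \db L
  - \frac{1}{b} \, i \partial \varphi \wedge \db \varphi \; .
\]
(b): by (a), the proper function $\varphi$ has bounded gradient, whence completeness.
The form $i \partial \db \varphi = \kappa \omega - \omega_1$ lies between $-\omega_1$ and
$\omega_1$.

\noindent (c): for $R > 0$, let $\chi$ be a smooth, concave, non-decreasing function on $\BR$,
equal to the identity on $(-\infty,R]$, and constant on $[R+1,\infty)$. Then
$0 \le \chi' \le 1$, and
\[
i \partial \db \chi(\varphi) \le \chi'(\varphi) \, i \partial \db \varphi
  \le \frac{\kappa}{2} \, \omega \; .
\]
The form $\omega_R := \kappa \omega - i \partial \db \chi(\varphi)$ is therefore positive.
It equals $\omega_1$ on $\{ \varphi < R \}$, and $d\chi(\varphi)$ has compact support.
By Stokes' Theorem,
\[
\int_{\{ \varphi < R \}} \omega_1^N \le \int_M \omega_R^N = \kappa^N \int_M \omega^N \; .
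\]
The right hand side is finite, and independent of $R$.
\end{Proof}

For the rest of this section, norms and adjoints are taken with respect to the metric
$\omega_1$ and the weight $e^{-\varphi}$:
\[
\|u\|^2 := \int |u|^2_{\omega_1} \, e^{-\varphi} \, \frac{\omega_1^N}{N!} \; .
\]
Recall the Bochner--Kodaira--Nakano identity \cite[Chap.~VII, \S~1]{D}. If
$\nabla = \nabla' + \nabla''$ is the Chern connection of a Hermitian holomorphic bundle, and
$\Theta$ its curvature, then
\begin{equation} \label{BKN}
\|\nabla'' u\|^2 + \|\nabla''^* u\|^2
= \|\nabla' u\|^2 + \|\nabla'^* u\|^2 + \bigl\langle [i\Theta,\Lambda] u , u \bigr\rangle
\end{equation}
for smooth forms $u$ of compact support. Here, $\Lambda$ denotes contraction with $\omega_1$.

\begin{Prop} \label{3C}
Let $p+q < N$. Every smooth $\pi$-valued $(p,q)$-form $u$ on $M$ of compact support satisfies
\[
\|u\|^2 \le 4 \bigl( \|\db u\|^2 + \|\db^* u\|^2 \bigr) \; .
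\]
\end{Prop}

\begin{Proof}
We first prove the same inequality for scalar forms $u$ of compact support on $X$.
On the trivial line bundle over $X$, with the metric $e^{-\varphi}$, consider the metric
connection
\[
\nabla := d - \partial \varphi + i \kappa \theta \; .
\]
Its curvature satisfies $i\Theta = i \partial \db \varphi - \kappa \omega = -\omega_1$. This is
of type $(1,1)$. Hence $\nabla$ is the Chern connection for the holomorphic structure
$\nabla'' = \db + i \kappa \theta^{0,1}$. On $(p,q)$-forms, $[i\Theta,\Lambda]$ is multiplication
by $N-p-q \ge 1$. By (\ref{BKN}),
\[
\|\nabla'' u\|^2 + \|\nabla''^* u\|^2 \ge \|u\|^2 \; .
\]
Let $e$ denote exterior multiplication by $i\kappa \theta^{0,1}$. According to (A1) and
Lemma~\ref{3B}~(a), we have pointwise
\[
|eu|^2 + |e^*u|^2 = \kappa^2 \, |\theta^{0,1}|_{\omega_1}^2 \, |u|^2
\le \kappa^2 \cdot \frac{2B^2}{\kappa} \, |u|^2 = \frac{1}{4} |u|^2 \; .
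\]
The pair $(\db u, \db^* u)$ thus differs from $(\nabla'' u, \nabla''^* u)$ by a pair of norm
at most $\|u\|/2$. So its own norm is at least $\|u\|/2$, as claimed.

Note that $\theta$ no longer occurs in the result: the form
\[
h(f,f') := \langle \db f, \db f' \rangle + \langle \db^* f, \db^* f' \rangle
  - \frac{1}{4} \langle f,f' \rangle
\]
on $(p,q)$-forms of compact support on $X$ is both positive semi-definite and
$\Gamma$-invariant. Given such forms $f_1,\ldots,f_l$, and vectors $v_1,\ldots,v_l$ in $\pi$,
the sum
\[
u := \sum_{j,\gamma} \gamma f_j \otimes \pi(\gamma) v_j
\]
defines a $\pi$-valued form on $M$. It satisfies
\[
\|\db u\|^2 + \|\db^* u\|^2 - \frac{1}{4} \|u\|^2
= \sum_{j,j',\gamma} h(\gamma f_j,f_{j'}) \, \langle \pi(\gamma) v_j , v_{j'} \rangle \; .
\]
The right hand side is the quadratic form in $(v_j)_j$ given by a matrix over $\BC[\Gamma]$,
which does not depend on $\pi$. Forms on $M$ with values in $\ell^2(\Gamma)$ are the same as
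forms on $X$. So by the first part of the proof, this matrix is positive in the regular
representation. Therefore, it is positive over $C_r^*(\Gamma)$, and hence in $\pi$.

Finally, a partition of unity and projections of finite rank show that forms $u$ of the above
type are dense, for the $C^1$-topology, among smooth forms of compact support.
\end{Proof}

\begin{Prop} \label{3D}
Let $k < N$, and let $\alpha$ be a closed $\pi$-valued $k$-form on $M$ with
$\|\alpha\| < \infty$. Then $\alpha = d\beta$, for a form $\beta$ with $\|\beta\| < \infty$.
\end{Prop}

Here, derivatives are taken in the sense of distributions.

\medskip

\begin{Proofof}{Proposition~\ref{3D}}
As $\omega_1$ is complete, smooth forms of compact support are dense in
$\operatorname{Dom} \db \cap \operatorname{Dom} \db^*$, for the graph norm
\cite[Chap.~VIII, \S~3]{D}. The proof, by cut-off and mollification, applies unchanged to flat
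bundles of Hilbert spaces. So the estimate from Proposition~\ref{3C} holds on all of
$\operatorname{Dom} \db \cap \operatorname{Dom} \db^*$. It follows
\cite[Chap.~VIII, \S~1]{D} that every $\db$-closed square integrable form of type $(p,q)$, with
$p+q<N$, equals $\db \beta$, for a square integrable $\beta$ of type $(p,q-1)$. For $q=0$, this
means that the form is zero. Choosing $\beta$ orthogonal to $\ker \db$, we may assume that
$\db^* \beta = 0$.

We claim that $\partial \beta$ is then square integrable, too. Apply (\ref{BKN}) to the flat
bundle $\pi$, with its metric multiplied by $e^{-\varphi}$. Its curvature is bounded, by
Lemma~\ref{3B}~(b). We obtain a constant $C'$ such that
\[
\| \partial u - \partial \varphi \wedge u \|^2 \le \|\db u\|^2 + \|\db^* u\|^2 + C' \|u\|^2
\]
for smooth $u$ of compact support. By density, the inequality holds for $u = \beta$.
Since $\partial \varphi$ is bounded, the claim follows.

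Now write $\alpha = \sum_{p \ge p_0} \alpha^{p,k-p}$. As $\alpha$ is closed, we have
$\db \alpha^{p_0,k-p_0} = 0$. Choose $\beta$ as above, with $\db \beta = \alpha^{p_0,k-p_0}$.
The form $\alpha - d\beta$ is closed and square integrable, and it only has components with
$p \ge p_0+1$. After at most $k+1$ such steps, the remaining form is zero.
\end{Proofof}

\section{First Main Theorem: vanishing below the middle degree}
\label{4}

We shall use two versions of de Rham's Theorem for a flat bundle $\pi$ of Hilbert spaces.
On a manifold with corners, smooth $\pi$-valued forms give a fine resolution of the local
system. On a manifold, so do the forms $\alpha$ for which $\alpha$ and $d\alpha$ are locally
square integrable. Indeed, the local Poincar\'e Lemma is given by bounded operators on
$L^2$-spaces \cite{IL}, and these can be tensored with $\pi$.

\begin{MThm} \label{4MT}
Let $M$ be an admissible manifold of dimension $N$, and $\pi$ a tempered representation of its
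fundamental group. Then $H^k(M,\pi) = 0$ for all $k < N$.
\end{MThm}

\begin{Proof}
The inclusion $j$ of $M$ into $\hat{M}$ is a contractible map in the sense of
\cite[Def.~1.1]{W}: there is a basis of open sub-sets of $\hat{M}$, whose pre-images are
contractible. Hence $Rj_* \pi$ is a local system extending $\pi$ \cite[Prop.~1.2]{W}, which we
still denote by $\pi$, and
\[
H^k(\hat{M},\pi) = H^k(M,\pi) \; .
\]
Any class is therefore represented by the restriction of a closed form $\alpha$, which is smooth
on the compact manifold $\hat{M}$. By (A3), we have $|\alpha|_\omega = O(L^{ak})$.
By Lemma~\ref{3B}~(a), the same bound holds for $|\alpha|_{\omega_1}$. Since $b \ge 2ak$, the
function
\[
|\alpha|^2_{\omega_1} \, e^{-\varphi} = |\alpha|^2_{\omega_1} \, (L+c)^{-b}
\]
is bounded. Lemma~\ref{3B}~(c) gives $\|\alpha\| < \infty$. According to Proposition~\ref{3D},
the form $\alpha$ has a locally square integrable primitive on $M$. Thus, its class is zero.
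\end{Proof}

\begin{Cor} \label{4A}
(a)~We have $\Sigma(\Mod_{g,n}) \subset [3g-3+n,\infty)$. \\[0.1cm]
(b)~Let $\Gamma$ be an arithmetic group of Hermitian type, and $N$ the complex dimension of its
symmetric space. Then $\min \Sigma(\Gamma) = N$.
\end{Cor}

\begin{Proof}
After passage to a sub-group of finite index, the manifold $M$ from Proposition~\ref{2B} or
Proposition~\ref{2C} is a classifying space, and Main Theorem~\ref{4MT} applies. In case (b),
the $N$-th $\ell^2$-Betti number is positive (\cite{B,CG1}; see also \cite{K}). Hence
$N \in \Sigma(\Gamma)$.
\end{Proof}

\section{Second Main Theorem: mapping class groups}
\label{5}

Let $2g-2+n>0$, and put $N := 3g-3+n$.

\begin{MThm} \label{5MT}
We have $\Sigma(\Mod_{g,n}) = \{ N \}$. In particular,
\[
H^k(\Mod_{g,n},\pi) = 0
\]
for every tempered representation $\pi$, and every $k \ne N$.
\end{MThm}

The proof requires control of the boundary of $\hat{\CT}$. A \emph{multicurve} is a non-empty
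set of isotopy classes of essential simple closed curves on $S$, which have pairwise disjoint
representatives. Multicurves are the simplices of the \emph{curve complex}, and they index the
boundary faces of $\hat{\CT}$.

\begin{Prop} \label{5A}
Let $\sigma$ be a multicurve consisting of $r$ curves, and $\Stab(\sigma)$ its stabilizer in
$\Mod_{g,n}$. Then $\Sigma(\Stab(\sigma)) \subset [N-r,\infty)$.
\end{Prop}

\begin{Proof}
Let $E \subset \Stab(\sigma)$ be the sub-group of finite index preserving each curve of $\sigma$,
and each of its sides. Cutting $S$ along $\sigma$ gives a central extension
\[
1 \longrightarrow Z \longrightarrow E \longrightarrow Q \longrightarrow 1
\]
\cite[Sect.~3.6]{FM}. Here, $Z$ is free Abelian on the Dehn twists $T_\gamma$, for
$\gamma \in \sigma$, and $Q$ is the product of the pure mapping class groups of the components of
$S - \sigma$. The dimensions of the Teichm\"uller spaces of these components add up to $N-r$.
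By Corollaries~\ref{4A}~(a) and \ref{1C}, we have $\Sigma(Q) \subset [N-r,\infty)$.

It remains to find a map $\tau$ as in Proposition~\ref{1D}. It is given by the twisting numbers of
\cite[Sect.~2.4]{MM}. For $\gamma \in \sigma$, the group $E$ acts on the set of arcs joining the
two boundary circles of the compactified annular cover associated to $\gamma$, taken up to homotopy
with fixed end points. The algebraic intersection number $\iota$ of such arcs is $E$-invariant, and
satisfies
\[
| \iota(x,x'') - \iota(x,x') - \iota(x',x'') | \le 1 \; .
\]
Fix an arc $x$, and put $\tau_\gamma(f) := \iota(x,fx)$, for $f \in E$. Then
$\tau_\gamma(ff') - \tau_\gamma(f) - \tau_\gamma(f')$ is bounded. For a suitable choice of sign of
$\iota$, we have $\tau_\gamma(T_\gamma^m) = m + O(1)$. If $\delta \in \sigma$ is distinct from
$\gamma$, then $T_\delta$ fixes an arc, namely any arc avoiding the lifts of a neighbourhood of
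$\delta$. Hence $\tau_\gamma(T_\delta^m) = O(1)$. So $\tau := (\tau_\gamma)_{\gamma \in \sigma}$ has
the required properties.
\end{Proof}

Fix a torsion free sub-group $\Gamma \subset \Mod_{g,n}$ of finite index, and put
$\hat{M} := \Gamma \backslash \hat{\CT}$. This is a classifying space for $\Gamma$. It is also a
compact, oriented, triangulable manifold with boundary, of real dimension $2N$.

\begin{Prop} \label{5B}
Let $\pi$ be a tempered representation of $\Gamma$. \\[0.1cm]
(a)~We have $H^j(\partial \hat{M},\pi) = 0$ for $j < N-1$. \\[0.1cm]
(b)~We have $H^j(\hat{M},\partial \hat{M};\pi) = 0$ for $j < N$.
\end{Prop}

\begin{Proof}
(a): the boundary of $\hat{\CT}$ is the union of closed faces, one for each curve. A set of these
faces has non-empty intersection if and only if the curves form a multicurve, and the intersection
is then contractible (\cite{Hv}, \cite[Sect.~5]{I}). The associated equivariant spectral sequence
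reads
\[
E_1^{p,q} = \bigoplus_\sigma H^q(\Gamma_\sigma, \pi \otimes \varepsilon_\sigma)
\Longrightarrow H^{p+q}(\partial \hat{M},\pi) \; .
\]
Here, $\sigma$ runs through representatives of the $\Gamma$-orbits of multicurves consisting of
$p+1$ curves, $\Gamma_\sigma := \Gamma \cap \Stab(\sigma)$, and $\varepsilon_\sigma$ is the sign of
the action of $\Gamma_\sigma$ on the set $\sigma$. The representation
$\pi \otimes \varepsilon_\sigma$ of $\Gamma_\sigma$ is tempered. By Proposition~\ref{5A}, we have
$E_1^{p,q} = 0$ for $q < N-(p+1)$, that is, for $p+q < N-1$.

\noindent (b): in the exact sequence
\[
H^{j-1}(\partial \hat{M},\pi) \longrightarrow H^j(\hat{M},\partial \hat{M};\pi)
\longrightarrow H^j(\hat{M},\pi) \; ,
\]
the outer terms vanish, by (a) and by Corollary~\ref{4A}~(a).
\end{Proof}

\begin{Proofof}{Main Theorem~\ref{5MT}}
Degrees $k < N$ are excluded by Corollary~\ref{4A}~(a). Let $k > N$. By Poincar\'e--Lefschetz
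duality,
\[
H^k(\Gamma,\pi) \cong H_{2N-k}(\hat{M},\partial \hat{M};\pi) \; .
\]
Proposition~\ref{5B}~(b) states that condition~(b) of Proposition~\ref{1B} holds for the pair
$(\hat{M},\partial \hat{M})$, in degree $2N-k < N$. Hence so does condition~(d), and the right hand
side is zero for all tempered $\pi$.

Finally, the Euler characteristic $\chi(\Gamma)$ is non-zero \cite{HZ}. It is the alternating sum of
the von Neumann dimensions of the kernels of the $\Delta_k$. So $\Delta_N$ has a non-zero kernel.
\end{Proofof}

\begin{Cor} \label{5C}
Choose any finite classifying space for $\Gamma$. \\[0.1cm]
(a)~All differentials of the $\ell^2$-cochain complex have closed range. In other words, all
Novikov--Shubin invariants of $\Gamma$ equal $\infty^+$. \\[0.1cm]
(b)~Zero is an isolated point of the spectrum of $\Delta_N$. The projection onto the kernel of
$\Delta_N$ is a matrix over $C_r^*(\Gamma)$, of trace $|\chi(\Gamma)|$. \\[0.1cm]
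(c)~Fix a word metric on $\Gamma$. There are constants $C_1, \epsilon > 0$ with the following
property. If $\Gamma'$ is a normal sub-group of finite index, without non-trivial elements of length
at most $R$, then for all $k$,
\[
\Bigl| \frac{\dim H^k(\Gamma',\BC)}{[\Gamma:\Gamma']} - \delta_{k,N} \, |\chi(\Gamma)| \Bigr|
\le C_1 e^{-\epsilon R} \; .
\]
\end{Cor}

\begin{Proof}
(a): if $\Delta_k$ is invertible, then the differentials into and out of degree $k$ have closed range.
For each differential, at least one of the two adjacent degrees is different from $N$.

\noindent (b): the first claim follows from (a), and the second from continuous functional calculus
(cmp.~\cite{LNP}).

\noindent (c): we use the argument of \cite{CW}. Let $k \ne N$. Choose $K$ larger than the norm of
$\Delta_k$ in all unitary representations, and put $P_m := (1 - \Delta_k/K)^m$. The normalized trace of
$P_m$ in $\ell^2(\Gamma/\Gamma')$ is at least $\dim H^k(\Gamma',\BC)/[\Gamma:\Gamma']$. If $m$ is at most
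a fixed positive multiple of $R$, then this trace equals the von Neumann trace of $P_m$. The latter
decays exponentially in $m$, since $\Delta_k$ is invertible. The case $k=N$ follows from the others,
and from $\chi(\Gamma') = [\Gamma:\Gamma'] \chi(\Gamma)$.
\end{Proof}

\section{Third Main Theorem: Siegel modular groups}
\label{6}

\begin{MThm} \label{6MT}
Let $g \ge 1$. Then $\Sigma(\Sp_{2g}(\BZ))$ is the set of all integers $k$ such that
$g(g+1)/2 \le k \le g^2$.
\end{MThm}

Degrees $k < g(g+1)/2$ are excluded by Corollary~\ref{4A}~(b), which also settles the case $g=1$.
Degrees $k > g^2$ are excluded since the virtual cohomological dimension equals $g^2$ \cite{BS}.
So let $g \ge 2$. We have to construct classes in the remaining degrees. \\

Let $\Gamma \subset \Sp_{2g}(\BZ)$ be the principal congruence sub-group of level three, and $X$ the
Siegel space, with its standard base point $o$. Fix $1 \le m \le g-1$, and put $r := g-m$.
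Let $P \subset \Sp_{2g}(\BR)$ be the stabilizer of the standard isotropic flag
\[
\langle e_1 \rangle \subset \langle e_1,e_2 \rangle \subset \ldots
\subset \langle e_1,\ldots,e_r \rangle \; .
\]
Its neutral component equals $UAH$. Here, $U$ is the unipotent radical, $H = \Sp_{2m}(\BR)$, and $A$
consists of the diagonal elements $a = (a_1,\ldots,a_r)$, with $a_s > 0$, which multiply $e_s$ by $a_s$.
Denote by $X_m = H \cdot o$ the symmetric space of $H$. Its real dimension is $2q$, where
$q := m(m+1)/2$. We have horospherical coordinates
\[
U \times A \times X_m \stackrel{\sim}{\longrightarrow} X \; , \quad
(u,a,ho) \longmapsto uah \, o \; .
\]
In these coordinates, the volume form is $a^{-2\rho} \, du \, da \, dx$, where $du$ and $da$ are Haar
measures, and $\rho = (g,g-1,\ldots,1)$. Put $\Gamma_U := \Gamma \cap U$ and
$\Gamma_H := \Gamma \cap H$.

If $V$ is a finite dimensional (non-unitary) representation of $H$, we give the trivial bundle
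$X_m \times V$ an $H$-invariant metric: the norm of $v$ at $ho$ is $|h^{-1}v|$, for a norm on $V$
which is invariant under the stabilizer of $o$.

\begin{Lem} \label{6A}
There are closed $q$-forms $\eta$ and $\eta'$ on $X_m$, with values in $V$ and in its dual $V^*$,
respectively, such that the following hold. Both forms are square integrable, both have support in a
set which is compact modulo $\Gamma_H$, and
\[
\int_{X_m} \eta \wedge \eta' \ne 0 \; .
\]
\end{Lem}

\begin{Proof}
Let $Y$ be the Borel--Serre compactification of $\Gamma_H \backslash X_m$. The $q$-th $\ell^2$-Betti
number of $Y$ is positive \cite{B,CG1}. The stabilizer in $\Gamma_H$ of each boundary face has an
infinite nilpotent normal sub-group. So all its $\ell^2$-Betti numbers vanish \cite{CG2}. By the
spectral sequence of the covering by closed faces, the same is true for $\partial Y$, with respect to
the covering with group $\Gamma_H$.

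The group $\Gamma_H$ is residually finite, hence sofic. For sofic groups, twisting a complex of finitely
generated free modules by $V$ multiplies its $\ell^2$-Betti numbers by $\dim V$ \cite[Thm.~1.1]{BJ}.
The long exact sequence of the pair now shows that the map
\[
\bar{H}^q \bigl( Y,\partial Y;\ell^2(\Gamma_H) \otimes V \bigr) \longrightarrow
\bar{H}^q \bigl( Y,\ell^2(\Gamma_H) \otimes V \bigr)
\]
is non-zero. By Poincar\'e--Lefschetz duality, its target is dual to
$\bar{H}^q ( Y,\partial Y;\ell^2(\Gamma_H) \otimes V^* )$. So there are two relative classes with
non-zero cup product. Represent them by smooth forms of compact support on $\Gamma_H \backslash X_m$,
and interpret these as forms on $X_m$.
\end{Proof}

\begin{Cons} \label{6B}
Choose a partition of $\{ 1,\ldots,g \}$ into $j_1 > \ldots > j_r$ and $i_1 > \ldots > i_m$. Let $w$ be
the element of the Weyl group such that
\[
w\rho = (-j_1,\ldots,-j_r,i_1,\ldots,i_m) \; .
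\]
The length $\ell$ of $w$ is the number of positive roots which are negative on $w\rho$. Write
$\epsilon_1,\ldots,\epsilon_g$ for the coordinates. The roots in question are the $r^2$ positive roots
involving only $\epsilon_1,\ldots,\epsilon_r$, the $rm$ roots $\epsilon_s - \epsilon_{r+l}$, and those
roots $\epsilon_s + \epsilon_{r+l}$ for which $i_l < j_s$. Thus,
\[
\ell = rg + t \; , \quad \text{where} \quad t := \# \{ (s,l) \mid i_l < j_s \} \; .
\]
Let $\Fu$ be the complexified Lie algebra of $U$. The weight $w\rho$ is dominant for $H$. By Kostant's
Theorem \cite{Ko}, there is a non-zero $AH$-stable space $V \subset \bigwedge^\ell \Fu^*$ of closed
forms, which injects into the cohomology of $\Fu$, and on which $A$ acts by $a^{w\rho-\rho}$. By
Poincar\'e duality for $\Fu$, and semi-simplicity of representations of $H$, there is an $H$-stable space
$V' \subset \bigwedge^{\dim \Fu - \ell} \Fu^*$ of closed forms, which the exterior product identifies
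with $V^*$.

Consider the elements of $\bigwedge \Fu^*$ as left invariant forms on $U$, and pull them back to
$X = U \times A \times X_m$. Choose dual bases $(v_\nu)$ of $V$ and $(v'_\nu)$ of $V'$. Write the forms
from Lemma~\ref{6A} as $\eta = \sum \eta_\nu \otimes v_\nu$ and
$\eta' = \sum \eta'_\nu \otimes v'_\nu$. Let $f$ be a smooth function of compact support on $A$, of
integral one. Define
\[
\Omega := \sum_\nu \eta_\nu \wedge v_\nu \; , \qquad
\Omega' := f(a) \, da \wedge \sum_\nu \eta'_\nu \wedge v'_\nu \; .
\]
These are closed, $U$-invariant forms on $X$, of complementary degrees. The degree of $\Omega$ is
$q+\ell$.
\end{Cons}

\begin{Prop} \label{6C}
The representation $\pi := \ell^2(\Gamma_U \backslash \Gamma)$ is tempered, and
$H^{q+\ell}(\Gamma,\pi) \ne 0$.
\end{Prop}

\begin{Proof}
The first claim holds since $\Gamma_U$ is nilpotent. Locally square integrable $\pi$-valued forms on
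$\Gamma \backslash X$ are the same as forms on $\Gamma_U \backslash X$, which are square integrable on
$\Gamma_U \backslash \Gamma K$, for every compact sub-set $K$ of $X$. Let us show that $\Omega$ is such a
form.

The projection $X \to U$ is equivariant for the action of $AH$ on $U$ by conjugation. The norm of
$v \in V$ at the point $uah \, o$ therefore equals $|(ah)^{-1}v| = a^{\rho - w\rho} |h^{-1}v|$, where we
use the norm at $o$. The square of $|\Omega|$ times the volume form is thus bounded by a constant
multiple of
\begin{equation} \label{dens}
a^{-2w\rho} \, |\eta(x)|^2 \, du \, da \, dx \; , \quad \text{where} \quad
a^{-2w\rho} = \prod_{s=1}^r (a_1 \cdots a_s)^{2(j_s - j_{s+1})} \; ,
\end{equation}
and $j_{r+1} := 0$. All exponents $j_s - j_{s+1}$ are positive.

Put $\xi_s := e_1 \wedge \ldots \wedge e_s$. This vector is fixed by $U$ and by $H$. Hence the Euclidean
norm of $(uah)^{-1} \xi_s$ equals $(a_1 \cdots a_s)^{-1}$. Assume that $uah \, o \in \gamma K$, with
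$\gamma \in \Gamma$. Then $\gamma^{-1} uah$ lies in a compact set depending only on $K$. Since
$\gamma^{-1} \xi_s$ is a non-zero integral vector, the norm of $(uah)^{-1} \xi_s$ is bounded from below.
Thus, the functions $a_1 \cdots a_s$, for $s = 1,\ldots,r$, are bounded from above on $\Gamma K$.
These functions are coordinates on $A$, in which $da$ is the multiplicative Haar measure. The quotient
$\Gamma_U \backslash U$ is compact, and $\eta$ is square integrable. It follows that the integral of
(\ref{dens}) over $\Gamma_U \backslash \Gamma K$ converges. So $\Omega$ defines a class in
$H^{q+\ell}(\Gamma,\pi)$.

The support of $\Omega'$ is compact modulo $\Gamma_U \Gamma_H$, and $\Omega'$ is square integrable on
$\Gamma_U \backslash X$. So $\Omega'$ is a closed, square integrable $\pi$-valued form of compact support
on $\Gamma \backslash X$. If the class of $\Omega$ were zero, then by Stokes' Theorem, the pairing of
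$\Omega$ with $\Omega'$ would vanish. But it equals
\[
\int_{\Gamma_U \backslash X} \Omega \wedge \Omega'
= \pm \vol(\Gamma_U \backslash U) \int_{X_m} \eta \wedge \eta' \ne 0 \; .
\]
\end{Proof}

\begin{Proofof}{Main Theorem~\ref{6MT}}
As the partition in Construction~\ref{6B} varies, the number $t$ takes every value from $0$ to $rm$.
By Proposition~\ref{6C}, the set $\Sigma(\Gamma)$ contains all integers in the interval
\[
I_m := \Bigl[ \, g(g-m) + \frac{m(m+1)}{2} \; , \; g^2 - \frac{m(m-1)}{2} \, \Bigr] \; ,
\]
for $m = 1,\ldots,g-1$. The upper end of $I_1$ is $g^2$, and the lower end of $I_{g-1}$ is $g(g+1)/2$.
For $m \le g-2$, the upper end of $I_{m+1}$ lies in $I_m$, because $m(m+1) \le gm$. So the $I_m$ cover
the interval from $g(g+1)/2$ to $g^2$.
\end{Proofof}

\begin{Rem}
(a)~For $g(g+1)/2 < k \le g^2$, the $k$-th $\ell^2$-Betti number of $\Sp_{2g}(\BZ)$ vanishes. In these
degrees, zero is therefore a non-isolated point of the spectrum of $\Delta_k$. We have not computed the
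corresponding Novikov--Shubin invariants. \\[0.1cm]
(b)~The proof of Main Theorem~\ref{5MT} breaks down for $\Sp_{2g}(\BZ)$ at Proposition~\ref{5A}.
A face of codimension $r$ of Harvey's bordification is a torus bundle of rank $r$ over a moduli space of
dimension $N-r$. The Baily--Borel strata of a Siegel modular variety have much larger codimension,
and their inertia groups contribute in a wider range of degrees.
\end{Rem}

\end{document}
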